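\documentclass[a4paper,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Mod}{mod}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\title[Uniformization by conformal weights]{Quasiconformal uniformization of all metric surfaces by conformal weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every metric surface with locally finite Hausdorff $2$-measure is quasiconformally homeomorphic to the space defined by a measurable conformal weight on a Riemannian surface. Reciprocality is not assumed, and the distortion constants are the sharp ones known from the reciprocal case. If a norm field is allowed in place of a weight, the homeomorphism preserves the modulus of every path family. The model spaces are complete and geodesic, which solves a problem of Ntalampekos. We also show that a closed surface is reciprocal if and only if it is conformally equivalent to an Ahlfors $2$-regular one.
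\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

A \emph{metric surface} is a connected metric space that is homeomorphic to a $2$-manifold, possibly with boundary, and has locally finite Hausdorff $2$-measure. A homeomorphism between metric surfaces is \emph{quasiconformal} if it changes the conformal modulus of path families by a bounded factor. It is \emph{conformal} if it does not change modulus at all.

Rajala \cite{Raj} showed that a metric plane is quasiconformally equivalent to a planar domain exactly when it satisfies a condition on moduli called \emph{reciprocality}. By work of Romney \cite{Rom} and Ikonen \cite{Iko}, every reciprocal surface admits a homeomorphism $f$ onto a Riemannian surface with
\begin{equation}\label{eq:sharp}
\frac{2}{\pi}\Mod\Gamma\le \Mod f\Gamma\le\frac{4}{\pi}\Mod\Gamma
\end{equation}
for all path families $\Gamma$. Neither constant can be improved.

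Without reciprocality, half of this theorem survives. Answering a question of Rajala and Wenger, Ntalampekos and Romney \cite{NR2} proved that every metric surface $X$ is the image of a Riemannian surface under a \emph{weakly quasiconformal} map $h$. Such a map may collapse continua, and it satisfies only the inequality $\Mod\Gamma\le K\Mod h\Gamma$. The case of length spaces had been settled in \cite{MW,NR1}. A one-sided inequality does not determine the quasiconformal type of $X$. Indeed, the round sphere parametrizes every metric sphere in this sense.

Concrete non-reciprocal surfaces come from conformal weights that degenerate. Ikonen and Romney \cite{IR} studied this construction and related its reciprocality to removable sets for conformal mappings. They suggested that collapsing of this kind may be essentially the only obstruction to uniformization, and formulated the suggestion as the question of Rajala and Wenger just mentioned. In this paper we prove it in a two-sided form: \emph{up to quasiconformal homeomorphism, every metric surface is given by a conformal weight.}

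\subsection{Motivating examples}

The weight $\chi_{\R^2\setminus\mathbb D}$ collapses the unit disk to a point, and the paths through that point have positive modulus. Thus any class of models for all metric surfaces must allow weights that vanish.

The way in which a weight tends to zero also matters. Let $E\subset\R^2$ be a Cantor set of area zero that is not removable for conformal embeddings \cite{AB}. By \cite{IR}, the weight $\min\{1,\dist(\cdot,E)^2\}$ defines a non-reciprocal plane. This weight is positive almost everywhere, so the infinitesimal conformal structure is almost everywhere the Euclidean one. Hence the conformal geometry of a surface is not determined by its tangent norms.

Finally, a metric surface need not be a length space. Its induced length metric can be infinite, can change the topology, and can have locally infinite area even when it is finite \cite{NR2}. So one cannot obtain a model simply by measuring lengths with the derivative of a weakly quasiconformal map.

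\subsection{Setting and main results}

Let $M$ be a Riemannian surface. A \emph{norm field} $N$ is a Borel family of seminorms $N_z$ on the tangent planes of $M$ such that the maximal and minimal stretchings satisfy $L(N)\in L^2_{\loc}(M)$ and $L(N)\le H\,l(N)$ almost everywhere, for some constant $H$. Thus almost every $N_z$ is a norm or is zero. We write $|dw|\le N$ if $|dw_z(v)|\le N_z(v)$ for almost every $z$ and all $v$, and we set
\begin{equation}\label{eq:dN}
d_N(z,z')=\sup\{w(z)-w(z') : w\in W^{1,2}_{\loc}(M)\cap C(M),\ |dw|\le N\}.
\end{equation}
This is the usual distance for measurable Finsler structures; compare \cite{DP}. It ignores changes of $N$ on null sets, and for continuous $N$ it is the infimum of $N$-lengths of paths. Let $M_N$ be the metric space obtained by identifying points at distance zero. For a weight $\omega\ge0$ in $L^2_{\loc}(M)$ and $N=\omega|\cdot|$, we write $M_\omega$.

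\begin{thm}\label{thm:weight}
Let $X$ be a metric surface. There are a Riemannian surface $M$ and a weight $\omega\in L^2_{\loc}(M)$ such that:
\begin{enumerate}[label=(\roman*)]
\item $M_\omega$ is a complete geodesic metric surface.
\item The quotient map $M\to M_\omega$ is continuous, has approximate metric derivative $\omega|\cdot|$ almost everywhere, and sends null sets to $\Hm^2$-null sets.
\item There is a homeomorphism $f\colon X\to M_\omega$ satisfying \eqref{eq:sharp} for every path family $\Gamma$.
\end{enumerate}
\end{thm}

The weight is only Borel and locally square integrable. We do not claim that it can be taken bounded or lower semicontinuous, as the norm fields in \cite{IR} are.

The constants in \eqref{eq:sharp} arise only because the tangent norms of $X$ need not be Euclidean. They disappear if we allow norm fields.

\begin{thm}\label{thm:conformal}
Every metric surface is conformally equivalent to a complete, geodesic, countably $2$-rectifiable metric surface of the form $M_N$.
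\end{thm}

Ntalampekos \cite[Problem 6.4]{Nta} asked for a proof that every metric surface is quasiconformally equivalent to a length space of locally finite area. Theorem~\ref{thm:conformal} solves this problem with dilatation $1$. Consequently, any statement about the modulus of path families that holds on complete geodesic metric surfaces holds on all metric surfaces, with the same constants.

\subsection{Conformal representatives}

Ikonen \cite[Open Problem A]{Iko} asked how regular a conformal representative of a reciprocal surface can be made. Among the properties he lists is locally $2$-bounded geometry. Ikonen and Romney \cite{IR} constructed a reciprocal plane whose isothermal parametrization cannot be made bi-Lipschitz by a conformal change of the target. For closed surfaces, we show that a quasisymmetric parametrization of an Ahlfors regular representative always exists.

\begin{thm}\label{thm:regular}
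A compact metric surface without boundary is reciprocal if and only if it is conformally equivalent to a geodesic Ahlfors $2$-regular surface that is quasisymmetric to a Riemannian surface.
\end{thm}

In particular, the reciprocal spheres of Rajala and the Ahlfors regular quasispheres of Bonk and Kleiner \cite{BK} are the same class up to conformal equivalence.

\subsection{Outline}

We start from a weakly quasiconformal map $h\colon M\to X$ given by \cite{NR2}. The Lipschitz functions on $X$ generate a closed subspace $\cV$ of $W^{1,2}_{\loc}(M)$, introduced in Section~\ref{sec:prelim}. Section~\ref{sec:compare} shows that $\cV$ and the tangent norms together determine modulus. Section~\ref{sec:exact} studies the distance obtained by using only functions from $\cV$ in \eqref{eq:dN}.

Section~\ref{sec:main} contains the two main steps. In the first, we shrink the field on the parts of small disks that are far from their boundary circles. This makes the distance continuous and the area finite. In the second, we shrink it on balls with a small sum of radii, until the restriction to $\cV$ has no effect on the distance. Neither step changes $\cV$. Theorem~\ref{thm:regular} is proved in Section~\ref{sec:reciprocal}.

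Several ideas are borrowed. Distances defined by gradient bounds, and their length property, come from the theory of Dirichlet forms \cite{Stu,Sto}. Deducing finite area from oscillation estimates is classical for Sobolev maps; see \cite{MM}. Proposition~\ref{prop:carried} is close to results of Meier and Rajala \cite{MR1,MR2} on the behavior of metric surfaces along almost every path; we include a proof of the form we need.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

The modulus of a path family $\Gamma$ is the infimum of $\int\rho^2\,d\Hm^2$ over Borel functions $\rho\ge0$ with $\int_\gamma\rho\,ds\ge1$ for all locally rectifiable $\gamma\in\Gamma$. A property holds for \emph{almost every path} if it fails only on a family of modulus zero. See \cite{HKST} for upper gradients and the spaces $N^{1,2}_{\loc}$.

The Jacobian of a seminorm $S$ on a Euclidean plane is $J(S)=\pi/|\{S\le1\}|$. We put $\cW=W^{1,2}_{\loc}(M)$, where local integrability includes neighborhoods of boundary points. We fix a complete translation-invariant metric for the topology of $\cW$. Charts take values in the closed upper half-plane, and a \emph{disk} in a chart is the intersection of this half-plane with an open disk centered in it. We also write $s_n(t)=\dist(t,n^{-1}\mathbb Z)$.

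\subsection{Parametrizations}

\begin{defi}
A \emph{parametrization} of a metric surface $(X,d)$ is a continuous proper surjection $h\colon M\to X$ with connected fibers that belongs to $N^{1,2}_{\loc}(M,X)$ and whose approximate metric derivative $N_h$ is a norm field.
\end{defi}

\begin{thm}[{\cite[Theorem 1.3]{NR2}}]\label{thm:NR}
Every metric surface has a parametrization.
\end{thm}

The cited theorem gives a continuous, proper, cell-like surjection $h$ with $\Mod\Gamma\le\frac4\pi\Mod h\Gamma$. By \cite[Theorem 1.4]{NR1}, this means that $h\in N^{1,2}_{\loc}$ and $L(N_h)^2\le\frac4\pi J(N_h)$ almost everywhere. Since $J(S)\le\frac\pi2L(S)l(S)$ for every seminorm, we get $L(N_h)\le2\,l(N_h)$.

We use the following standard facts \cite{Kir,LW}. If $(x_i)$ is dense in $X$ and $u_i=d(x_i,\cdot)$, then
\begin{equation}\label{eq:md}
N_h=\sup_i|d(u_i\circ h)|\quad\text{almost everywhere.}
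\end{equation}
Up to a null set, $\{N_h=0\}$ is a countable union of compact sets with $\Hm^2$-null images. Up to a null set, $\{N_h\neq0\}$ is a disjoint union of compact \emph{regular pieces} $K_j$. Each $K_j$ lies in a chart, $N_h$ is continuous on it, $h|_{K_j}$ is bi-Lipschitz, and
\begin{equation}\label{eq:piece}
d(h(z),h(z'))=(1+o(1))\,N_{h,z}(z'-z)
\end{equation}
uniformly for $z,z'\in K_j$ as $|z-z'|\to0$. On $K_j$ the area formula holds with Jacobian $J(N_h)$.

For continuous $w\in\cW$ and Borel $g\ge0$ we have the coarea formula \cite{MSZ}
\begin{equation}\label{eq:coarea}
\int_\R\int_{\{w=t\}}g\,d\Hm^1\,dt=\int_Mg\,|\nabla w|.
\end{equation}

\begin{lemm}\label{lem:injective}
$N_h=0$ almost everywhere on the union $F$ of the non-degenerate fibers of $h$.
\end{lemm}

\begin{proof}
The set $F$ is $\sigma$-compact. Let $\Phi=(u_i\circ h,u_j\circ h)$. By \eqref{eq:coarea}, almost every level set of $u_i\circ h$ has locally finite length, so it contains only countably many non-degenerate fibers. Thus $\Phi(F)$ meets almost every vertical line in a countable set and has area zero. By the area formula, $\det D\Phi=0$ almost everywhere on $F$. By \eqref{eq:md}, $N_h$ is then degenerate, hence zero, almost everywhere on $F$.
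\end{proof}

We may and do choose the regular pieces so that $h^{-1}(h(K_j))=K_j$.

\subsection{The function space of a parametrization}

Let $\cV=\cV(d)$ be the closure in $\cW$ of
\[
\{u\circ h : u \text{ is locally Lipschitz on }(X,d)\}.
\]
This is a linear subspace containing the constants, and $dw=0$ almost everywhere on $\{N_h=0\}$ for all $w\in\cV$. By Mazur's lemma, $\cV$ contains the almost everywhere limit of any sequence in $\cV$ that is bounded in $\cW$. It follows that $\Phi(w_1,\dots,w_m)\in\cV$ whenever $\Phi$ is Lipschitz and $w_i\in\cV$. In particular, $\cV$ is closed under maxima, minima, and products of locally bounded functions.

\begin{lemm}\label{lem:continuum}
Let $C\subset M$ be a continuum. If continuous functions that are constant on $C$ converge in $\cW$ to a continuous function $w$, then $w$ is constant on $C$.
\end{lemm}

\begin{proof}
A subsequence converges to $w$ outside a set of capacity zero. If $C$ is non-degenerate, each nonempty relatively open subset of $C$ contains a non-degenerate continuum and so has positive capacity. Hence $w$ is constant on a dense subset of $C$.
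\end{proof}

Thus the continuous members of $\cV$ are constant on the fibers of $h$. We also regard them as continuous functions on $X$.

\section{Comparing two metrics}\label{sec:compare}

\subsection{The regular set carries almost every path}

\begin{prop}\label{prop:carried}
Let $h$ be a parametrization of $X$ with regular pieces $K_j$. Almost every path in $X$ has zero length outside $R=\bigcup_jh(K_j)$.
\end{prop}

\begin{proof}
Almost every path has zero length in a given $\Hm^2$-null set. It therefore suffices to treat a Borel set $A\subset X$ for which $E=h^{-1}(A)$ is null.

Fix a Lipschitz function $u$ on $X$. Let $Z_t$ be the set of points of $A$ that lie in a non-degenerate subcontinuum of $\{u=t\}$. We claim that
\begin{equation}\label{eq:Zt}
\Hm^1(Z_t)=0\quad\text{for almost every }t.
\end{equation}
Let $g\in L^2_{\loc}$ be an upper gradient of $h$. By \eqref{eq:coarea}, for almost every $t$ the set $S=\{u\circ h=t\}$ satisfies $\Hm^1(S\cap E)=0$, and $1+g$ is locally $\Hm^1$-integrable on $S$. A compact subset of $S$ has only countably many non-degenerate components. Each of these is a continuum of finite length, so it is the image of a rectifiable path that covers almost every point at most twice. The map $h$ is absolutely continuous along this path. Hence $h$ sends the part of the component lying in $E$ to an $\Hm^1$-null set. Preimages of continua under $h$ are continua, so \eqref{eq:Zt} follows.

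Next let $\gamma$ be a path of constant speed with $x=\gamma(s)\in A$, $u(x)=t$ and $(u\circ\gamma)'(s)\ne0$. We claim that $x\in Z_t$. Take a neighborhood $\Delta$ of $x$ homeomorphic to a closed disk. For small $\varepsilon$, the set $\Delta\cap\{u=t\}$ separates $\gamma(s-\varepsilon)$ from $\gamma(s+\varepsilon)$ in $\Delta$, and it meets the subpath between them only at $x$. Since $\Delta$ is unicoherent, one component of this set already separates the two points. That component contains $x$, and it is non-degenerate because a point does not separate $\Delta$.

Suppose that the paths with positive length in $A$ have positive modulus. By subadditivity we may assume that they lie in a compact set and have diameter at least some $r_0>0$. By the duality theorem of \cite{ADS}, there is a probability measure $\mathbf P$ on these paths such that
\[
\nu(B)=\int\Big(\int_\gamma\chi_B\,ds\Big)\,d\mathbf P(\gamma)
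\]
is a finite measure with $\nu\ll\Hm^2$. Then $\nu(A)>0$. The set of points where $\limsup_{r\to0}\nu(B(x,r))/r^2=\infty$ is $\Hm^2$-null \cite[Section 2.4]{AT}. So there are a Borel set $A'\subset A$ with $\nu(A')>0$ and a constant $C$ such that $\nu(B(x,r))\le Cr^2$ for all $x\in A'$ and $r>0$.

If $r<r_0/4$, each of our paths that meets $B(x,r)$ has length at least $r$ in $B(x,2r)$. For $x\in A'$, the $\mathbf P$-probability of meeting $B(x,r)$ is therefore at most $4Cr$. Consequently, $\mathbf P$-almost every path avoids any given $\Hm^1$-null subset of $A'$.

Consider the pairs $(\gamma,t)$ such that, for some $s$, we have $\gamma(s)\in A'$, $u(\gamma(s))=t$ and $(u\circ\gamma)'(s)\neq0$. They form an analytic set. By the two claims, its section over almost every $t$ is $\mathbf P$-null. Fubini's theorem and the area formula on the line show that, for $\mathbf P$-almost every $\gamma$, we have $(u\circ\gamma)'=0$ almost everywhere on $\gamma^{-1}(A')$. Apply this to all the functions $u_i=d(x_i,\cdot)$. The speed of $\gamma$ is $\sup_i|(u_i\circ\gamma)'|$, so $\nu(A')=0$. This is a contradiction.
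\end{proof}

\subsection{The modulus inequality}

For norm fields $N,N'$ with the same zero set, put
\[
K(N,N')=\esssup_{\{N\neq0\}}\ \Big(\sup_{v\neq0}\frac{N'(v)}{N(v)}\Big)^2\,\frac{J(N)}{J(N')}.
\]
This number does not change if either field is multiplied by a positive function.

\begin{prop}\label{prop:compare}
Let $d$ and $d'$ make $X$ a metric surface with the same topology. Suppose that $h$ is a parametrization for both metrics, with derivatives $N$ and $N'$, and that $\cV(d)=\cV(d')$. Then $N$ and $N'$ vanish on the same set up to measure zero, and for every path family $\Gamma$,
\[
\Mod_d\Gamma\le K(N,N')\Mod_{d'}\Gamma .
\]
\end{prop}

\begin{proof}
The first statement follows from \eqref{eq:md}. Choose regular pieces that work for both metrics, and let $R$ be the union of their images. We identify the points of $R$ with their preimages. Put $g=\sup_vN'(v)/N(v)$ on $R$ and $g=0$ elsewhere. By the area formula,
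\begin{equation}\label{eq:garea}
g^2\,d\Hm^2_d\le K(N,N')\,d\Hm^2_{d'}.
\end{equation}

For $u$ locally $d$-Lipschitz, put $G_u=\sup_v|d(u\circ h)(v)|/N(v)$ on $R$ and $G_u=0$ elsewhere. Since $N$ has bounded distortion, there is a constant $C$ with
\begin{equation}\label{eq:Gu}
\int_BG_u^2\,d\Hm^2_d\le C\int_{h^{-1}(B)}|\nabla(u\circ h)|^2
\end{equation}
for Borel sets $B$. By Proposition~\ref{prop:carried}, for almost every unit-speed path $\gamma$ in $(X,d)$, almost every parameter is a density point of one of the sets $\gamma^{-1}(h(K_j))$. The restriction of $u\circ h$ to $K_j$ is differentiable almost everywhere. So \eqref{eq:piece} gives $|(u\circ\gamma)'|\le G_u\circ\gamma$ almost everywhere, for almost every $\gamma$.

Let $v=d'(x_i,\cdot)$. Choose locally $d$-Lipschitz functions $v_n$ with $v_n\circ h\to v\circ h$ in $\cW$ and almost everywhere. By \eqref{eq:Gu}, we can arrange that $\sum_nG_{v_{n+1}-v_n}\in L^2_{\loc}(X)$. For almost every compact unit-speed path $\gamma$, the derivatives $(v_n\circ\gamma)'$ then converge in $L^1$. Moreover, $v_n\circ\gamma\to v\circ\gamma$ almost everywhere, again by Proposition~\ref{prop:carried}. As $v\circ\gamma$ is continuous, it is absolutely continuous. Applying \eqref{eq:piece} for both metrics at density points gives $|(v\circ\gamma)'|\le g\circ\gamma$.

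This holds for all $i$. Hence almost every $\gamma$ is absolutely continuous for $d'$, with speed at most $g\circ\gamma$. If $\rho$ is admissible for $\Gamma$ in $(X,d')$, then $\rho g$ is admissible for almost every path of $\Gamma$ in $(X,d)$. Now use \eqref{eq:garea}.
\end{proof}

\section{Constructing a metric from a norm field}\label{sec:exact}

Fix a parametrization $h\colon M\to(X,d)$ and its space $\cV$. For a norm field $N$, let
\[
\cA(N)=\{w\in\cV:|dw|\le N\}.
\]
This set is convex, symmetric, and closed in $\cW$. It is stable under adding constants, taking maxima and minima, and composing with $1$-Lipschitz functions of one variable.

\subsection{Exact fields}

\begin{defi}
The norm field $N$ is \emph{exact} if:
\begin{enumerate}[label=(E\arabic*)]
\item $\bigcup_{t>0}t\cA(N)$ is dense in $\cV$;
\item there is a sequence $w_i\in\cA(N)$ with $N=\sup_i|dw_i|$ almost everywhere.
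\end{enumerate}
\end{defi}

The field $N_h$ is exact, by \eqref{eq:md}. Every exact field has the same zero set as $N_h$, up to measure zero. We first show that exact fields exist in every conformal class.

\begin{lemm}\label{lem:exists}
Let $N^*$ be a Borel family of norms on $M$ with bounded distortion. Then $\lambda N^*$ is an exact norm field for some Borel function $\lambda\ge0$.
\end{lemm}

\begin{proof}
After multiplying $N^*$ by a function, we have $N_h\le N^*\le\frac A2N_h$ for some constant $A\ge2$. Let $\mu$ be the measure with density $L(N_h)^2$.

We claim that, for each Borel set $Z$ and $\varepsilon>0$, there are a Borel set $Z'$ with $\mu(Z')<\varepsilon$ and a countable set $\cF\subset\cV$ such that, almost everywhere,
\[
\sup_{w\in\cF}|dw|\quad
\begin{cases}
\le AN_h&\text{on }Z',\\
=N^*&\text{on }Z\setminus Z',\\
=0&\text{elsewhere.}
\end{cases}
\]
Consider pairs $(K,\ell)$ of the following kind. The set $K$ is a compact subset of $Z$ and of a regular piece, small enough that the factor $1+o(1)$ in \eqref{eq:piece} is at least $1/2$ on $K$. The function $\ell$ is linear in the chart, with $|\ell|\le N^*_z$ for all $z\in K$. By Lusin's theorem, there are countably many such pairs with $\sup\chi_K|\ell|=N^*$ almost everywhere on $Z$.

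For each pair, $\ell\circ(h|_K)^{-1}$ extends to an $A$-Lipschitz function $u$ on $X$. Since $h^{-1}(h(K))=K$, there is an open set $O\supset h(K)$, $O\ne X$, with $\mu(h^{-1}(O)\setminus K)$ as small as we like. For large $n$, the function
\[
w=\min\{s_n\circ u,\ \dist(\cdot,X\setminus O)\}\circ h
\]
has $dw=\pm\ell$ almost everywhere on $K$, satisfies $|dw|\le AN_h$, and vanishes outside $h^{-1}(O)$. Let $\cF$ consist of these functions, and let $Z'$ be the union of the sets $h^{-1}(O)\setminus K$. This proves the claim.

Put $Z_0=M$. Apply the claim to $Z_j$ with $\varepsilon=A^{-4(j+1)}$ to obtain $Z_{j+1}=Z_j'$ and $\cF_j$. The function $k(z)=\sup\{j:z\in Z_j\}$ is finite $\mu$-almost everywhere. Let $N=A^kN^*$, with $N=0$ where $N^*=0$ or $k=\infty$. Then $L(N)\in L^2_{\loc}$. We have $A^j\cF_j\subset\cA(N)$, and these functions realize $N$ on $\{k=j\}$. This gives (E2). Since $N\ge N_h$ almost everywhere, (E1) holds as well.
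\end{proof}

\begin{lemm}\label{lem:shrink}
If $N$ is exact and $0\le\psi\in t\cA(N)$ for some $t>0$, then $e^{-\psi}N$ is exact.
\end{lemm}

\begin{proof}
Let $w\in\cA(N)$ and $w_n=(1+t/n)^{-1}e^{-\psi}s_n(w)$. Then $w_n\in\cA(e^{-\psi}N)$, and $|dw_n|\to e^{-\psi}|dw|$ almost everywhere. This gives (E2).

If $w$ is also bounded, the functions $w\min\{1,(2-\psi/n)_+\}$ converge to $w$ in $\cW$. Their differentials are bounded by multiples of $N$ and vanish on $\{\psi>2n\}$. So each lies in a multiple of $\cA(e^{-\psi}N)$, and (E1) follows.
\end{proof}

We will shrink a field infinitely many times. Let $N$ be exact, $F\subset\cA(N)$ finite, and $\varepsilon>0$. An \emph{$(F,\varepsilon)$-reduction} of $N$ is an exact field $N'=\lambda N$, with $\lambda\le1$, such that every member of $F$ is at distance less than $\varepsilon$ from $\cA(N')$ in $\cW$.

\begin{lemm}\label{lem:limit}
Let $N_1$ be exact. Finite sets $F_k\subset\cA(N_k)$ and numbers $\varepsilon_k>0$ can be prescribed, in terms of $N_1,\dots,N_k$, with the following property. If each $N_{k+1}$ is an $(F_k,\varepsilon_k)$-reduction of $N_k$, then $N_\infty=\lim N_k$ is exact.
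\end{lemm}

\begin{proof}
We require that $\varepsilon_{k+1}\le\varepsilon_k/2$ and that $F_{k+1}$ contain an $\varepsilon_k$-approximant of each member of $F_k$. Successive approximants form a Cauchy sequence whose limit lies in every $\cA(N_j)$, hence in $\cA(N_\infty)$. So each member of $F_k$ is within $2\varepsilon_k$ of $\cA(N_\infty)$.

Fix a dense sequence in $\cV$ and a compact exhaustion $(M_k)$ of $M$. Using exactness of $N_k$, add finitely many functions to $F_k$ so that:
\begin{enumerate}[label=(\alph*)]
\item each of the first $k$ terms of the dense sequence is within $1/k$ of a multiple of a member of $F_k$;
\item $\max_{w\in F_k}|dw|\ge N_k-|\cdot|/k$ on $M_k$ outside a set of area $2^{-k}$.
\end{enumerate}
Choose $\varepsilon_k$ so small that (a) and (b), with their error terms doubled, survive moving each member of $F_k$ by $2\varepsilon_k$. Then (a) gives (E1) for $N_\infty$. Since $N_k\ge N_\infty$, (b) and the Borel--Cantelli lemma give (E2).
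\end{proof}

\subsection{The metric of a tame field}

A norm field $N$ is \emph{tame} if all members of $\cA(N)$ have continuous representatives, and the pseudometric
\[
\delta_N(z,z')=\sup\{w(z)-w(z'):w\in\cA(N)\}
\]
is continuous on $M\times M$ and has locally finite Hausdorff $2$-measure. Every norm field smaller than a tame one is tame. By Lemma~\ref{lem:continuum}, $\delta_N$ descends to a continuous pseudometric on $X$, which we denote by the same symbol.

\begin{prop}\label{prop:tame}
Let $N$ be exact and tame. Then $\delta=\delta_N$ is a length metric inducing the topology of $X$. The map $h$ is a parametrization of $(X,\delta)$ with derivative $N$, and $\cV(\delta)=\cV$. The set $\cA(N)$ consists exactly of the $1$-Lipschitz functions on $(X,\delta)$.
\end{prop}

\begin{proof}
Members of $\cA(N)$ are $1$-Lipschitz by definition. Each function $\delta(x,\cdot)$ is the supremum of countably many members of $\cA(N)$, so it lies in $\cA(N)$. So does every $1$-Lipschitz function $u$, since $u=\inf_i(u(x_i)+\delta(x_i,\cdot))$.

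Fix $x\in X$ and let $Z=\{\delta(x,\cdot)=0\}$. Suppose that $Z$ contains a non-degenerate continuum $C$. All members of $\cA(N)$ are constant on the continuum $h^{-1}(C)$. By (E1) and Lemma~\ref{lem:continuum}, every $d$-Lipschitz function is then constant on $C$, which is absurd. Hence the closed set $Z$ is totally disconnected, and $x$ has arbitrarily small relatively compact neighborhoods $U$ with $\partial U\cap Z=\emptyset$.

For such a $U$, let $2\varepsilon=\min_{\partial U}\delta(x,\cdot)>0$. The function $(\varepsilon-\delta(x,\cdot))_+$ vanishes near $\partial U$. Multiplying it by a $d$-Lipschitz cutoff shows that $\chi_U(\varepsilon-\delta(x,\cdot))_+\in\cA(N)$. Thus $\delta(x,\cdot)\ge\varepsilon$ outside $U$. It follows that $\delta$ is a metric with the right topology.

A locally $\delta$-Lipschitz function agrees on each compact set with a Lipschitz one, so it lies in $\cV$. Together with (E1), this gives $\cV(\delta)=\cV$. The functions $\delta(x_i,\cdot)\circ h$ have the common weak upper gradient $L(N)$, so $h\in N^{1,2}_{\loc}(M,(X,\delta))$. Its derivative is at most $N$ by \eqref{eq:md}, and at least $N$ by (E2).

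Finally, a locally $1$-Lipschitz function on $(X,\delta)$ has differential bounded by $N$. It therefore lies in $\cA(N)$ and is $1$-Lipschitz. Apply this to the distance from a point measured by chains with steps shorter than $\varepsilon$. We find that any two points $x,y$ are joined by arbitrarily fine chains of length arbitrarily close to $\delta(x,y)$. By local compactness, nearby points are joined by geodesics. The induced length distance from a point is thus finite and locally $1$-Lipschitz, so it equals $\delta$.
\end{proof}

\section{Proof of the uniformization theorems}\label{sec:main}

\subsection{Continuity and finite area}

The next lemma controls the oscillation of all members of $\cA$ on one disk. Gradients and stretchings are measured in the chart.

\begin{lemm}\label{lem:disk}
Let $N$ be exact, and let $B$ be a disk of radius $r$ such that $2B$ is relatively compact in a chart. Suppose that $L(N)\le\omega$ on $2B$ and $a>\|\omega\|_{L^2(2B)}$. Let $I(z)$ be the horizontal chord of $2B$ through $z$, and put
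\[
Z_B=\Big\{z\in2B:\int_{I(z)}\omega\,ds>2a\Big\}.
\]
There is an exact field $N'=e^{-\psi}N$, with $\psi\ge0$, such that:
\begin{enumerate}[label=(\roman*)]
\item every member of $\cA(N')$ has essential oscillation at most $28a$ on $B$;
\item every member of $\cA(N)$ agrees almost everywhere outside $Z_B$ with a member of $\cA(N')$.
\end{enumerate}
\end{lemm}

\begin{proof}
\emph{Step 1: localization.} Let $Q$ be a disk concentric with $B$, of radius between $r$ and $2r$. Its boundary $S$ relative to $M$ is a circle or an arc. Let $c=c(w)$ be the mean of the trace of $w$ on $S$. We claim that $Q$ can be chosen so that
\begin{equation}\label{eq:loc}
\chi_Q\,(|w-c|-4a)_+\in\cV\quad\text{for all }w\in\cA(N).
\end{equation}
By the Cauchy--Schwarz inequality, $\int_S\omega\,ds\le4a$ for a set of radii of positive measure.

Fix $w\in\cA(N)$ and locally Lipschitz functions $v_n$ on $X$ with $v_n\circ h\to w$ rapidly in $\cW$. For almost every radius in this set, the convergence is uniform on $S$, and $|w-c|\le4a$ on $S$. For suitable $\eta_n\to0$, the function $(|v_n-c|-4a-\eta_n)_+$ then vanishes near $h(S)$. The fibers of $h$ are connected, so $X\setminus h(S)$ is the disjoint union of the open sets $h(Q)\setminus h(S)$ and $X\setminus h(\overline Q)$. Setting our function equal to zero on the second set gives a locally Lipschitz function. Letting $n\to\infty$ proves \eqref{eq:loc} for $w$.

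One radius works for a countable dense subset of $\cA(N)$. Since $c(w)$ depends continuously on $w$, it works for all of $\cA(N)$.

\emph{Step 2: the depth function.} The members of $\cA(N)$ that vanish outside $Q$ form a closed lattice, bounded in $\cW$. Let $\varphi\ge0$ be its greatest element. Integration along horizontal lines gives $\varphi(z)\le\int_{I(z)}\omega\,ds$ almost everywhere on $Q$. Hence $\{\varphi>2a\}\subset Z_B$ up to a null set. By \eqref{eq:loc} and maximality of $\varphi$,
\begin{equation}\label{eq:depth}
|w-c|\le4a+\varphi\quad\text{on }Q,\text{ for all }w\in\cA(N).
\end{equation}
Define $\psi=(\varphi/a-8)_+$. By Lemma~\ref{lem:shrink}, the field $N'=e^{-\psi}N$ is exact.

\emph{Step 3: proof of (i).} Let $w\in\cA(N')$ and let $v$ be the function in \eqref{eq:loc}. Put $b_j=e^{-(j-8)_+}$ and $B_j=a\sum_{0\le i<j}b_i$. We show by induction that
\[
(v-B_j)_+\le b_j(\varphi-ja)_+ .
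\]
For $j=0$ this is the maximality of $\varphi$. If it holds for $j$, then $v'=(v-B_{j+1})_+/b_{j+1}$ vanishes on $\{\varphi\le(j+1)a\}$. On the complementary set we have $e^{-\psi}\le b_{j+1}$, so $|dv'|\le N$ there. Thus $\min\{\varphi,(j+1)a\}+v'$ lies in $\cA(N)$ and vanishes outside $Q$. It is therefore at most $\varphi$, which is the assertion for $j+1$.

Consequently $v\le a\sum_ib_i\le10a$, and so $|w-c|\le14a$ on $Q$.

\emph{Step 4: proof of (ii).} Let $w\in\cA(N)$ and $\theta=(8a-\varphi)_+$. Put $w'=w$ outside $Q$, and
\[
w'=c+\max\{-\theta,\min\{w-c,\theta\}\}\quad\text{on }Q.
\]
By \eqref{eq:depth}, $(|w-c|-\theta)_+\le2\varphi$ on $Q$. Since $\varphi=0$ outside $Q$, the identity
\[
w-w'=\min\{(w-c-\theta)_+,2\varphi\}-\min\{(c-w-\theta)_+,2\varphi\}
\]
holds on all of $M$. Hence $w'\in\cV$.

Almost everywhere, $dw'$ is one of $dw$, $\pm d\varphi$ and $0$, and it vanishes on $\{\varphi\ge8a\}$. So $w'\in\cA(N')$. Finally, \eqref{eq:depth} shows that $w'=w$ on $\{\varphi\le2a\}$.
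\end{proof}

\begin{prop}\label{prop:area}
For every exact field $N_1$ there is an exact and tame field $N=\lambda N_1$, with $\lambda\le1$, such that null sets of $M$ have zero Hausdorff $2$-measure for $\delta_N$.
\end{prop}

\begin{proof}
Fix a locally finite cover of $M$ by compact sets $C_1,C_2,\dots$, each inside a chart. We construct a sequence as in Lemma~\ref{lem:limit}.

Given $N_k$, choose a small $r<1/k$. Cover each of $C_1,\dots,C_k$ by the disks $B$ of radius $r$ centered at a maximal $r$-separated subset. Within one chart, the disks $2B$ have universally bounded overlap. Apply Lemma~\ref{lem:disk} to these finitely many disks in succession, always with
\[
\omega=L(N_k),\qquad a=a_B=\|\omega\|_{L^2(2B)}+r^2 .
\]
Call the resulting exact field $N_{k+1}$. Each $w\in\cA(N_k)$ agrees outside $Z=\bigcup_BZ_B$ with some $w'\in\cA(N_{k+1})$.

Let $z$ be a point with $\omega(z)>0$ that is a Lebesgue point both of $\omega^2$ and of the restriction of $\omega$ to its horizontal line. As $r\to0$, uniformly over the disks with $z\in2B$,
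\[
\int_{I(z)}\omega\,ds\le(4+o(1))\,r\omega(z),\qquad a_B\ge(\sqrt{2\pi}-o(1))\,r\omega(z).
\]
Since $2\sqrt{2\pi}>4$, we have $z\notin Z$ for small $r$. Hence $\int_ZL(N_k)^2\to0$, and $d(w-w')\to0$ in $L^2$.

The set $\{N_k\neq0\}$ has positive area, and the area of its intersection with $Z$ tends to zero. So $w=w'$ on a set of area bounded below inside a fixed compact set. The Poincar\'e inequality gives $w-w'\to0$ in $\cW$. For small $r=r_k$, the field $N_{k+1}$ is therefore an $(F_k,\varepsilon_k)$-reduction of $N_k$. By Lemma~\ref{lem:limit}, the limit $N$ is exact.

On each disk $B$ of stage $k$, every member of $\cA(N)$ has essential oscillation at most
\[
28\big(\|L(N_1)\|_{L^2(2B)}+r_k^2\big).
\]
For the disks covering a fixed $C_i$, this tends to zero uniformly as $k\to\infty$. Hence the members of $\cA(N)$ have equicontinuous representatives, and $\delta_N$ is continuous.

The same quantity bounds the $\delta_N$-diameter of $B$. Summing squares over the disks that meet a compact set $K\subset C_i$ and letting $k\to\infty$, we get
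\[
\Hm^2_{\delta_N}(K)\le C\int_KL(N_1)^2 ,
\]
with $C$ depending only on the chart. Thus the measure is locally finite. The inequality extends to relatively open subsets of $C_i$ by exhaustion, so null sets have measure zero.
\end{proof}

\subsection{Eliminating the function space}

For a tame field we have $\delta_N\le d_N$. The distance $\delta_N$ still depends on $X$ through $\cV$, whereas $d_N$ depends only on $N$. We now shrink the field until the two agree.

\begin{prop}\label{prop:intrinsic}
For every exact and tame field $N_1$ there is an exact field $N=\lambda N_1$, with $\lambda\le1$, such that $d_N=\delta_N$.
\end{prop}

\begin{proof}
Let $G$ be the set of points $z\in M$ near which $y\mapsto L(N_1)(y)/|y-z|$ is integrable. Its complement is null. The Riesz potential estimate for Sobolev functions and the Poincar\'e inequality give the following fact. If $z,z'\in G$ lie in a connected open set $U$, there is a finite constant $C(z,z',U)$ with
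\begin{equation}\label{eq:access}
|w(z)-w(z')|\le C(z,z',U)
\end{equation}
for all continuous $w\in\cW$ satisfying $|dw|\le N_1$ on $U$.

\emph{Step 1: chains with short jumps.} Let $N\le N_1$ be exact, and write $\delta=\delta_N$ and $D=d_N$. Fix $z,z'\in G$ and $\eta\in(0,1)$. For $\Lambda>1$, define
\[
p(y)=\inf\Big\{\sum_{i=1}^m\min\{D,\Lambda\delta\}(y_{i-1},y_i)+\Lambda\delta(y_m,y)\Big\},
\]
where the infimum is over all finite sequences $y_0=z,y_1,\dots,y_m$ in $G$. This function is $\Lambda$-Lipschitz for $\delta$, so $p\in\cV$ by Proposition~\ref{prop:tame}. Also $|p(y)-p(y')|\le D(y,y')$ for $y,y'\in G$.

Fix a direction in a chart. Averaging over parallel segments shows that, on almost every line in that direction, the $D$-distance between two points is at most the $N$-length of the segment joining them. Using a countable dense set of directions, we conclude that $|dp|\le N$. Thus $p\in\cA(N)$. Since $p(z)=0$, it follows that $p(z')\le\delta(z,z')$.

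So there is a chain in $G$ from $z$ to $z'$ with
\[
\sum_i\min\{D,\Lambda\delta\}(y_{i-1},y_i)<\delta(z,z')+\eta .
\]
Call a step a \emph{jump} if $\Lambda\delta<D$ for that step. The jumps have total $\delta$-length at most $(\delta(z,z')+1)/\Lambda$. Taking $\Lambda$ large, we can put the two ends of each jump in an open ball $B_i=B_\delta(x_i,r_i)\subset X$, with $\sum r_i\le\eta$.

\emph{Step 2: shrinking on the jumps.} For $t>0$, let
\[
\psi=t\max_i\min\{1,(2-\delta(x_i,\cdot)/r_i)_+\},\qquad N'=e^{-\psi}N,
\]
with $\psi=0$ if there are no jumps. By Lemma~\ref{lem:shrink}, $N'$ is exact. Since $\delta$ is a length metric, each $B_i$ is connected, and hence so is $h^{-1}(B_i)$. On this set $N'=e^{-t}N$. By \eqref{eq:access}, the $d_{N'}$-length of each jump tends to zero as $t\to\infty$. The other steps have $d_{N'}\le D$. For large $t$ we obtain
\begin{equation}\label{eq:pair}
d_{N'}(z,z')\le\delta_N(z,z')+2\eta .
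\end{equation}

Let $w\in\cA(N)$. The set $w(\bigcup_i2B_i)$ lies in a finite union $T$ of intervals of total length at most $4\eta$. Put
\[
w'=\int_0^w\chi_{\R\setminus T}(s)\,ds .
\]
Then $dw'=\chi_{\{w\notin T\}}\,dw$, which vanishes where $\psi>0$. Hence
\begin{equation}\label{eq:uniform}
w'\in\cA(N'),\qquad|w'-w|\le4\eta .
\end{equation}
The differential of $w$ vanishes almost everywhere on the preimage of a null set. So, for each compact $K$, the finite measure $T\mapsto\int_{K\cap\{w\in T\}}|\nabla w|^2$ is absolutely continuous. It follows that $w'\to w$ in $\cW$ as $\eta\to0$. Given $F$ and $\varepsilon$, the field $N'$ is therefore an $(F,\varepsilon)$-reduction of $N$ when $\eta$ is small.

\emph{Step 3: the limit.} List the pairs from a countable dense subset of $G$ as $(z_k,z_k')$, with each pair repeated infinitely often. Construct $N_{k+1}$ from $N_k$ and $(z_k,z_k')$ by Steps 1 and 2, with $\eta\le2^{-k}$ small enough for Lemma~\ref{lem:limit}. The limit $N$ is exact.

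By iterating \eqref{eq:uniform}, each member of $\cA(N_k)$ is uniformly within $2^{3-k}$ of a member of $\cA(N)$. Thus $\delta_{N_k}\le\delta_N+2^{4-k}$. By \eqref{eq:pair},
\[
d_N(z_k,z_k')\le d_{N_{k+1}}(z_k,z_k')\le\delta_N(z_k,z_k')+2^{5-k}.
\]
Hence $d_N\le\delta_N$ on a dense set of pairs. The function $d_N$ is lower semicontinuous, being a supremum of continuous functions, and $\delta_N$ is continuous. So $d_N\le\delta_N$ everywhere.
\end{proof}

\subsection{Proof of Theorems \ref{thm:weight} and \ref{thm:conformal}}

Both theorems follow from a statement in which the tangent norms of the model are prescribed up to scaling.

\begin{thm}\label{thm:general}
Let $h\colon M\to(X,d)$ be a parametrization, and let $N^*$ be a Borel family of norms on $M$ with bounded distortion. There are a norm field $N=\lambda N^*$ and a complete geodesic metric $d'$, making $X$ a metric surface with the same topology, such that:
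\begin{enumerate}[label=(\roman*)]
\item $d_N(z,z')=d'(h(z),h(z'))$ for all $z,z'\in M$. In particular, $(X,d')$ is isometric to $M_N$.
\item $h$ is a parametrization of $(X,d')$ with derivative $N$, and it sends null sets to $\Hm^2_{d'}$-null sets.
\item For every path family $\Gamma$ in $X$,
\[
K(N_h,N)^{-1}\Mod_d\Gamma\le\Mod_{d'}\Gamma\le K(N,N_h)\Mod_d\Gamma .
\]
\end{enumerate}
\end{thm}

\begin{proof}
Apply Lemma~\ref{lem:exists}, Proposition~\ref{prop:area} and Proposition~\ref{prop:intrinsic} in turn. We get an exact and tame multiple $N_0$ of $N^*$ with $d_{N_0}=\delta_{N_0}=:\delta$. By Proposition~\ref{prop:tame}, $\delta$ is a length metric on $X$, the pair $(N_0,\delta)$ satisfies (i) and (ii), and $\cV(\delta)=\cV(d)$.

It remains to achieve completeness. Choose a proper locally Lipschitz function on $(X,\delta)$ and a continuous function $q\ge1$ that bounds its local Lipschitz constant. Let $d'$ be the infimum of $\int_\gamma q\,ds_\delta$ over paths, and let $N=(q\circ h)N_0$. Closed bounded sets of $(X,d')$ are compact, so $d'$ is complete and geodesic. Near each point $x$ we have $d'=(q(x)+o(1))\delta$. Thus (ii) holds and $\cV(d')=\cV(d)$. Now (iii) follows from Proposition~\ref{prop:compare}, applied in both directions.

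For (i), the functions $d'(x,h(\cdot))$ are admissible in \eqref{eq:dN}, so $d_N\ge d'$. Conversely, let $w$ be admissible in \eqref{eq:dN}. Fix $z\in M$, and suppose that $q\le P$ on $B_\delta(h(z),r)$. Truncate $w-w(z)$ between $-\theta$ and $\theta$, where $\theta=P(r-\delta(z,\cdot))_+$. The truncated function is continuous, with differential bounded by $PN_0$. Since $d_{N_0}=\delta$, it is $P$-Lipschitz for $\delta$. It vanishes at $z$, so the truncation is inactive where $\delta(z,\cdot)<r/2$.

Hence $w$ descends to $X$, and its pointwise $\delta$-Lipschitz constant is everywhere at most $q$. Integrating along paths shows that $w$ is $1$-Lipschitz for $d'$. Therefore $d_N\le d'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conformal}]
Take $h$ from Theorem~\ref{thm:NR}. Apply Theorem~\ref{thm:general} with $N^*=N_h$ where $N_h$ is a norm, and $N^*=|\cdot|$ elsewhere. Both constants in (iii) equal $1$. By (ii), the images of the regular pieces cover $(X,d')$ up to an $\Hm^2$-null set, so this space is countably $2$-rectifiable.
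\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weight}]
Every planar norm $S$ has a distance ellipse, which realizes its Banach--Mazur distance to the Euclidean plane. In linear coordinates where this ellipse is a disk,
\begin{equation}\label{eq:ellipse}
L(S)^2\le\frac4\pi J(S),\qquad J(S)\le\frac\pi2\,l(S)^2;
\end{equation}
see \cite{Rom} and \cite[Section 4]{Iko}.

Take $h$ from Theorem~\ref{thm:NR}. The distance ellipses of $N_h$, completed by disks on $\{N_h=0\}$, form a measurable field of bounded eccentricity. By the measurable Riemann mapping theorem, we may precompose $h$ with a quasiconformal homeomorphism from another Riemannian surface so that all these ellipses become disks. If $M$ has boundary, we apply that theorem on its double. The new map is again a parametrization, and its derivative satisfies \eqref{eq:ellipse} almost everywhere.

Now apply Theorem~\ref{thm:general} with $N^*=|\cdot|$, so that $N=\omega|\cdot|$. By \eqref{eq:ellipse}, $K(N_h,N)\le\pi/2$ and $K(N,N_h)\le4/\pi$. This gives \eqref{eq:sharp}.
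\end{proof}

\section{Reciprocal surfaces}\label{sec:reciprocal}

We now prove Theorem~\ref{thm:regular}. A surface conformally equivalent to an Ahlfors $2$-regular one is reciprocal \cite{Raj}. Conversely, let $X$ be a closed reciprocal surface, and let $h\colon M\to X$ be a quasiconformal homeomorphism from a closed Riemannian surface \cite{Iko}. Then $h$ is a parametrization, and preimages of null sets are null \cite{Raj}.

We first show that $\cV=\cW$. If $w$ is smooth on $M$, then $w\circ h^{-1}\in N^{1,2}(X)$. By \cite{AGS}, it is the almost everywhere limit of uniformly bounded Lipschitz functions whose slopes are bounded in $L^2(X)$. Their compositions with $h$ are bounded in $\cW$, by quasiconformality, and converge to $w$ almost everywhere. So $w\in\cV$.

In particular, $N_h\neq0$ almost everywhere. Let $N^*=N_h/l(N_h)$. After a change on a null set, there is a constant $H\ge2$ with $|\cdot|\le N^*\le H|\cdot|$ everywhere.

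By Lusin's theorem, there are open sets $U_j$ of area at most $2^{-j}$ such that $N^*$ is continuous on $M\setminus U_j$. Let $m$ be the uncentered maximal function of the integrable function $1+\sum_jj\chi_{U_j}$. It is lower semicontinuous, finite almost everywhere, and at least $j$ on $U_j$. So $N^*$ is continuous on each set $\{m\le t\}$. Define
\[
k(z)=\#\{j\ge1:m(z)>H^{4j}\},\qquad N=H^kN^*,
\]
where the values on the null set $\{m=\infty\}$ are irrelevant. Then $N$ is comparable to $\sigma|\cdot|$, where $\sigma=m^{1/4}$.

By the theorem of Coifman and Rochberg \cite{CR}, the mean of $\sigma^3$ over any ball is at most a constant times its infimum on that ball. Hence the measure $\mu$ with density $\sigma^2$ is doubling. Morrey's inequality shows that the members of $\cA(N)$ are continuous, and gives the upper bound in
\begin{equation}\label{eq:DS}
\delta_N(z,z')\approx\mu(B(z,r))^{1/2},\qquad r=\dist_M(z,z').
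\end{equation}
The lower bound follows by testing with a small multiple of $(\inf_{B(z,r)}\sigma)\,(r-\dist_M(z,\cdot))_+$. As in \cite{DS}, \eqref{eq:DS} and doubling imply that $(M,\delta_N)$ is Ahlfors $2$-regular and that the identity $M\to(M,\delta_N)$ is quasisymmetric. In particular, $N$ is tame.

We check that $N$ is exact. Condition (E1) holds because $N\ge|\cdot|$. For (E2), fix $z$ with $k(z)<\infty$ and work in a chart. Points $y$ near $z$ have $k(y)\ge k(z)$. If $k(y)>k(z)$, then $N_y\ge H^{k(z)+1}|\cdot|$. The points with $k(y)=k(z)$ lie in a set on which $N^*$ is continuous. In both cases, given $\varepsilon>0$, we have $N_y\ge(1-\varepsilon)N_z$ for $y$ close to $z$.

Let $\ell$ be a linear function with $|\ell|\le(1-\varepsilon)N_z$. For small $r$, truncating $\ell(\cdot-z)$ between $\pm(r-\dist_M(z,\cdot))_+$ gives a member of $\cA(N)$ that equals $\ell(\cdot-z)$ near $z$. Therefore
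\[
\liminf_{t\to0^+}\frac{\delta_N(z,z+tv)}{t}\ge N_z(v)
\]
for every $v$. By \eqref{eq:md}, applied to the identity $M\to(M,\delta_N)$, the distance functions from a dense sequence of points satisfy (E2).

By Proposition~\ref{prop:tame} and compactness, $\delta_N$ is a geodesic metric on $X$ with $\cV(\delta_N)=\cV(d)$. Since $N$ is a positive multiple of $N_h$, Proposition~\ref{prop:compare} shows that the identity $(X,d)\to(X,\delta_N)$ is conformal. This completes the proof.

\end{document}
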